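\documentclass{amsart}

\usepackage{amssymb}
\usepackage[a4paper, margin=3cm]{geometry}

\newcommand\R{{\mathbb{R}}}
\newcommand\E{{\mathbb{E}}}
\newcommand\PP{{\mathbb{P}}}
\newcommand\QQ{{\mathbb{Q}}}
\newcommand\BL{\operatorname{BL}}
\newcommand\Div{\operatorname{div}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\cN{\mathcal{N}}
\newcommand\one{\mathbf{1}}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[The Brascamp--Lieb inequality for measurable data]{On the nonlinear Brascamp--Lieb inequality for measurable data, and the anisotropic Michael--Simon inequality}
\author{Claude}
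\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a nonlinear Brascamp--Lieb inequality, in Gagliardo--Nirenberg form, for data that vary merely measurably within a compact convex set.
The argument is an induction on scales with gaussian windows, in which the scales are chosen by a stopping time and the errors are absorbed by a bounded martingale.
Its core is a substitute for the monotonicity formula that requires no symmetry.
From this we deduce the anisotropic Michael--Simon inequality in every dimension and codimension, under a rank condition on the integrand that is also necessary.
For hypersurfaces the condition holds for every norm.
\end{abstract}
\maketitle

\section{Introduction}
Given linear maps $L_j:\R^n\to\R^{n_j}$ and exponents $p_j\in(0,1]$, where $1\leq j\leq m$, the Brascamp--Lieb inequality \cite{BL} is the estimate
\begin{equation}\label{BL}
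\int_{\R^n}\prod_{j=1}^m f_j^{p_j}(L_jx)\,dx\leq\BL(\mathbf L,\mathbf p)\prod_{j=1}^m\Bigl(\int_{\R^{n_j}}f_j\Bigr)^{p_j}
\end{equation}
for nonnegative integrable $f_j$.
It contains the inequalities of H\"older, Young and Loomis--Whitney.
By \cite{BCCT}, the best constant $\BL(\mathbf L,\mathbf p)$ is finite exactly when
\begin{equation}\label{char}
\sum_{j=1}^m p_jn_j=n\qquad\text{and}\qquad\dim W\leq\sum_{j=1}^m p_j\dim(L_jW)\quad\text{for all subspaces }W\subseteq\R^n.
\end{equation}

Bennett, Bez, Buschenhenke, Cowling and Flock \cite{BBBCF} showed that \eqref{BL} survives locally when the $L_j$ are replaced by $C^{1+\theta}$ submersions.
Their proof moves between scales at a cost governed by the modulus of continuity of the differentials.
In geometric problems, however, the data often come from a weak solution of a differential equation.
There is then no modulus of continuity, and there may be no maps at all, only a measurable field of differentials.
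Our aim is to prove a Brascamp--Lieb inequality in this generality.

In the absence of maps we follow Gagliardo and Nirenberg, and measure derivatives in place of projections.
Let $\mu$ be a finite positive measure on $\R^n$ and let $L$ be a bounded Borel field of $\ell\times n$ matrices.
We write $\Div(L\mu)$ for the $\R^\ell$-valued distribution $\varphi\mapsto-\int L\nabla\varphi\,d\mu$, and $\|\cdot\|$ for the total variation of a measure.
If $\Div(L\mu)$ is a finite measure, we set
\[
\cD(L,\mu)=\min\prod_{i=1}^{\ell}\|e_i\cdot\Div(L\mu)\|,
\]
the minimum being taken over all orthonormal bases $(e_i)$ of $\R^\ell$.

\begin{theorem}\label{main}
Fix $\mathbf p$, and let $\cK$ be a compact convex set of tuples $\mathbf L$ with $\BL(\mathbf L,\mathbf p)<\infty$.
There are $\epsilon,C>0$, depending only on $\cK$ and $\mathbf p$, with the following property.
Let $\mu$ be a probability measure on $\R^n$ and let $\mathbf L:\R^n\to\cK$ be a Borel map such that each $\Div(L_j\mu)$ is a finite measure.
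Then $\mu$ has a density $f$, and
\begin{equation}\label{nlbl}
\int_{\R^n}f^{1+\epsilon}\leq C\prod_{j=1}^m\cD(L_j,\mu)^{\epsilon p_j}.
\end{equation}
\end{theorem}

Finiteness of the constant is an open condition \cite{BBFL}, so $\cK$ may be a small ball about any datum satisfying \eqref{char}, but no smallness is assumed.
The finiteness hypothesis is necessary.
Indeed, for constant $\mathbf L$ and a gaussian $f$ of covariance $H^{-1}$, inequality \eqref{nlbl} says that $\det H\leq C'\prod_j\det(L_jHL_j^*)^{p_j}$.
Taking $H=\lambda I$ and $H=I+\lambda\Pi_W$, where $\Pi_W$ is the orthogonal projection onto $W$, gives \eqref{char}.

If $v_1,\dots,v_n$ are measurable vector fields whose joint values lie in a compact convex set of invertible matrices, then Theorem \ref{main} gives
\[
|E|^{n-1}\leq C\prod_{j=1}^n\|\Div(\one_Ev_j)\|
\]
for sets $E$ of finite measure.
For constant fields and convex $E$ this is the Loomis--Whitney inequality, up to the constant.
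In general derivatives are larger than projections.
So Theorem \ref{main} does not contain the theorem of \cite{BBBCF}, and we do not obtain a sharp constant.
Nor do we address the restriction Brascamp--Lieb conjecture discussed there.

Theorem \ref{main} rests on the following result, which also applies to singular measures.
Here and below $B(x,r)$ is a closed ball.

\begin{theorem}[Almost monotonicity]\label{mono}
Let $1\leq d\leq n$, and let $\cA$ be a compact convex set of $\ell\times n$ matrices, all of rank at least $d$.
There are $\epsilon,C>0$ with the following property.
Let $\mu$ be a nonzero finite positive measure on $\R^n$ and let $A:\R^n\to\cA$ be a Borel map such that $\sigma=\Div(A\mu)$ is a finite measure.
Then $\sigma\neq0$, and whenever $0<r_0\leq\|\mu\|/\|\sigma\|$,
\begin{equation}\label{monoineq}
\int_{\R^n}\sup_{0<r\leq r_0}\left(\frac{r^{-d}\mu(B(x,r))}{r_0^{-d}\mu(B(x,r_0))}\right)^{\epsilon}d\mu(x)\leq C\|\mu\|.
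\end{equation}
The constants depend only on $n$, an upper bound for the Hilbert--Schmidt norms of the elements of $\cA$, and a lower bound for their $d$th singular values.
\end{theorem}

When $\mu$ is the area measure of a $d$-dimensional minimal surface and $A$ is the orthogonal projection onto its tangent plane, the ratio in \eqref{monoineq} is at most $1$ on balls that avoid the boundary.
This is the classical monotonicity formula.
For critical points of anisotropic energies there is in general no such formula \cite{All74}, and this has long obstructed their theory.
In particular, it has been a basic problem to decide whether the Sobolev inequality of Michael and Simon \cite{MS} and Allard \cite{All72} holds for them.
Theorem \ref{mono} settles this problem for all integrands; see Theorem \ref{MSthm}.
For example, if $\cN$ is any smooth norm on $\R^n$ and $n\geq3$, then every compact immersed hypersurface $\Sigma$ satisfies
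\begin{equation}\label{hyp}
|\Sigma|^{\frac{n-2}{n-1}}\leq C\Bigl(|\partial\Sigma|+\int_\Sigma|H_\cN|\Bigr),
\end{equation}
where $H_\cN$ is the mean curvature associated with the energy $\int_\Sigma\cN(\nu)$ and $\nu$ is the unit normal.
The constant depends only on $n$ and on the constants comparing $\cN$ with the euclidean norm.

The closest earlier results that we know of concern two-dimensional surfaces.
De Philippis and Pigati \cite{DP}, building on unpublished work of Almgren, proved the Michael--Simon inequality for surfaces in $\R^3$ and convex integrands close to the area.
Their main tool is a multilinear Kakeya-type inequality for two rough vector fields in the plane.
Firester and Tsiamis \cite{FT} extended this approach to surfaces in every codimension.
For Lipschitz curves in higher dimensions, the multilinear Kakeya inequality of Guth \cite{Guth} loses a small power of the scale.

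Theorem \ref{mono} also has antecedents in the theory of measures under differential constraints.
Pointwise rank conditions are known to give absolute continuity and dimension bounds \cite{DR,ADHR}.
When $d=n$, quantitative estimates were obtained for symmetric positive matrices by Serre \cite{Serre}, and under smallness assumptions by Allard \cite{All86} and by De Philippis, Palmieri and Rindler \cite{DPR}.
The ideas that our proof borrows are credited in Section \ref{Sect:strategy}.

\subsubsection*{Structure of the paper}
Section \ref{Sect:app} contains the applications, and Section \ref{Sect:strategy} explains the method informally.
The induction on scales is carried out in Section \ref{Sect:ind}, and Theorems \ref{mono} and \ref{main} are deduced from it in Section \ref{Sect:main}.

\section{Applications}\label{Sect:app}

\subsection{Geometric measure theory}
Let $2\leq d<n$, and let $G(n,d)$ be the Grassmannian of $d$-planes in $\R^n$.
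A $d$-varifold in an open set $U\subseteq\R^n$ is a Radon measure $V$ on $U\times G(n,d)$.
Its projection to $U$ is denoted by $\|V\|$.
Its upper and lower densities $\Theta^*(V,x)$ and $\Theta_*(V,x)$ are the upper and lower limits of $\|V\|(B(x,r))/(\omega_dr^d)$ as $r\to0$, where $\omega_d$ is the volume of the unit ball in $\R^d$.
Immersed submanifolds and integral varifolds have density at least $1$ almost everywhere.

Let $F$ be a positive $C^1$ function on $G(n,d)$.
Define the $n\times n$ matrix $A_F(T)$ by
\begin{equation}\label{stress}
\langle A_F(T),G\rangle=\frac{d}{ds}\Big|_{s=0}F\bigl((I+sG)T\bigr)\,J_T(I+sG)
\end{equation}
for all $n\times n$ matrices $G$, where $J_T$ is the $d$-dimensional Jacobian on $T$.
The right-hand side depends only on $G|_T$, so $A_F(T)=A_F(T)\Pi_T$.
The first variation of the energy $\int F\,dV$ is
\[
\delta_FV(g)=\int\langle A_F(T),Dg(x)\rangle\,dV(x,T),\qquad g\in C_c^1(U;\R^n).
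\]

\begin{theorem}[Anisotropic Michael--Simon inequality]\label{MSthm}
The following are equivalent.
\begin{enumerate}
\item[(a)] For every probability measure $\lambda$ on $G(n,d)$, the matrix $\int A_F\,d\lambda$ has rank at least $d$.
\item[(b)] There is a constant $C$ such that
\begin{equation}\label{MS}
\Bigl(\int|\phi|^{\frac{d}{d-1}}\,d\|V\|\Bigr)^{\frac{d-1}{d}}\leq C\int|\Pi_T\nabla\phi|\,dV+C\int|\phi|\,d|\delta_FV|
\end{equation}
whenever $V$ is a $d$-varifold in an open set $U$, $\delta_FV$ is a Radon measure, $\Theta^*(V,x)\geq1$ for $\|V\|$-almost every $x$, and $\phi\in C_c^1(U)$.
\end{enumerate}
\end{theorem}

Condition (a) is one half of the \emph{atomic condition} of De Philippis, De Rosa and Ghiraldin \cite{DDG}.
The other half asks that the rank equal $d$ only when $\lambda$ is a Dirac mass.

\begin{proof}
Assume (a), and let $\cA$ be the convex hull of $A_F(G(n,d))$.
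This set is compact and consists of the averages in (a).
Suppose first that $\mu$, $A$ and $\sigma$ are as in Theorem \ref{mono}, and that $\mu$ has upper density at least $1$ almost everywhere.
If $r_0=\|\mu\|/\|\sigma\|$, then the integrand in \eqref{monoineq} is at least $(\omega_dr_0^d/\|\mu\|)^\epsilon$.
Hence
\begin{equation}\label{iso}
\|\mu\|^{\frac{d-1}{d}}\leq C\|\sigma\|.
\end{equation}

Now let $V$ and $\phi$ be as in (b).
Disintegrate $V=\|V\|\otimes V_x$, and put $A(x)=\int A_F\,dV_x\in\cA$.
Then $\Div(A\|V\|)=-\delta_FV$ in $U$, and $|A(x)\xi|\leq C\int|\Pi_T\xi|\,dV_x(T)$ for all $\xi$.
For $t>0$, let $\mu_t$ be the restriction of $\|V\|$ to the open set $U_t=\{|\phi|>t\}$, and let
\[
\Gamma(t)=\int_{U_t\times G(n,d)}|\Pi_T\nabla\phi|\,dV.
\]
Choose $\eta\in C^1(\R)$ equal to $0$ on $(-\infty,t]$ and to $1$ on $[t+\delta,\infty)$, with $0\leq\eta'\leq2/\delta$.
By the product rule,
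\[
\bigl\|\Div\bigl(\eta(|\phi|)A\|V\|\bigr)\bigr\|\leq|\delta_FV|(U_t)+C\,\frac{\Gamma(t)-\Gamma(t+\delta)}{\delta}.
\]
Letting $\delta\to0$ shows that $\|\Div(A\mu_t)\|\leq|\delta_FV|(U_t)-C\Gamma'(t)$ for almost every $t$.
As $U_t$ is open, $\mu_t$ inherits the density bound, so \eqref{iso} applies to it.
By Minkowski's inequality, the left-hand side of \eqref{MS} is at most $\int_0^\infty\|\mu_t\|^{(d-1)/d}\,dt$, and \eqref{MS} follows.

Conversely, suppose that $b=\int A_F\,d\lambda$ has rank $k<d$.
Let $W=(\ker b)^\perp$ and, for $c>0$, let $V=c\,\mathcal H^k|_W\otimes\lambda$.
Since $b=b\Pi_W$, we have $\delta_FV=0$, and $\Theta^*(V,\cdot)=\infty$ on $W$.
For a fixed $\phi$ with $\phi(0)\neq0$, the left-hand side of \eqref{MS} is a positive multiple of $c^{(d-1)/d}$ and the right-hand side is a multiple of $c$.
So \eqref{MS} fails for small $c$.
\end{proof}

\begin{corollary}\label{examples}
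Inequality \eqref{MS} holds in each of the following cases.
\begin{enumerate}
\item[(i)] The integrand $F$ satisfies the atomic condition.
\item[(ii)] We have $d=n-1$ and $F(\nu^\perp)=\cN(\nu)$ for unit vectors $\nu$, where $\cN$ is a norm that is $C^1$ away from the origin.
If $|\xi|\leq\cN(\xi)\leq\Lambda|\xi|$, then the constant depends only on $n$ and $\Lambda$.
\item[(iii)] For all $T$, the operator norm of $A_F(T)-F(T)\Pi_T$ is less than $F(T)/(n-d+1)$.
This holds for all $F$ in a $C^1$ neighbourhood of the area integrand $F=1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Case (i) is immediate.
In the other cases we fix $\lambda$ and put $b=\int A_F\,d\lambda$.

In case (ii), the weighted normal of a hyperplane transforms by the cofactor matrix.
So \eqref{stress} gives $A_F(\nu^\perp)\xi=\cN(\nu)\xi-\langle\nabla\cN(\nu),\xi\rangle\nu$.
By the triangle inequality,
\[
\Lambda|b\xi|\geq\cN(b\xi)\geq\int\cN(\nu)\bigl(\cN(\xi)-|\langle\nabla\cN(\nu),\xi\rangle|\bigr)\,d\lambda,
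\]
and the integrand is nonnegative because $\cN$ is a norm.
Let $\xi$ range over the unit circle of a two-dimensional subspace.
For each $\nu$, the linear form $\langle\nabla\cN(\nu),\cdot\rangle$ has norm at most $\Lambda$ and vanishes at two opposite points of this circle.
The integrand is therefore at least $1/2$ on a proportion $1/(\pi\Lambda)$ of the circle.
On averaging, we find a point of the circle with $|b\xi|\geq1/(2\pi\Lambda^2)$.
By the min-max principle, the $(n-1)$th singular value of $b$ is at least $1/(2\pi\Lambda^2)$.

In case (iii), let $c=\int F\,d\lambda$.
The symmetric matrix $\int F(T)\Pi_T\,d\lambda$ has trace $dc$ and eigenvalues in $[0,c]$, so its $d$th eigenvalue is at least $c/(n-d+1)$.
It differs from $b$ by less than this amount in operator norm, so $b$ has rank at least $d$.
\end{proof}

Inequality \eqref{hyp} is case (ii), with $\phi=1$ on $\Sigma$.
We record two further consequences, which for the area are proved by means of the monotonicity formula.
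The relation between \eqref{MS} and compactness is also discussed in \cite{DP}.

\begin{corollary}\label{density}
Suppose that $F$ satisfies (a).
There is a constant $c>0$ such that the following hold.
\begin{enumerate}
\item[(i)] If $\delta_FV=0$ in $U$ and $\Theta^*(V,\cdot)\geq1$ almost everywhere, then $\|V\|(B(x,r))\geq cr^d$ whenever $x\in\operatorname{supp}\|V\|$ and $B(x,r)\subset U$.
\item[(ii)] Suppose that $V_k\to V$ as Radon measures, that $\Theta^*(V_k,\cdot)\geq1$ almost everywhere, and that the measures $|\delta_FV_k|$ are locally uniformly bounded.
Then $\Theta_*(V,\cdot)\geq c$ almost everywhere.
If $F$ satisfies the atomic condition, then $V$ is rectifiable.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\lambda=0$ in case (i), and let $\lambda$ be a subsequential weak limit of $|\delta_FV_k|$ in case (ii).
In both cases $V$ satisfies \eqref{MS} with $\lambda$ in place of $|\delta_FV|$.
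Put $\theta(r)=\|V\|(B(x,r))$.
Testing with radial cutoffs gives
\[
\theta(r)^{\frac{d-1}{d}}\leq C\theta'(r)+C\lambda(B(x,r))
\]
for almost every $r$.
If $\lambda=0$, then $(\theta^{1/d})'\geq1/(Cd)$, and (i) follows.

In case (ii), the ratio $\lambda(B(x,r))/\theta(r)$ stays bounded as $r\to0$ for $\|V\|$-almost every $x$.
If $x$ is an atom of $\|V\|$, then $\Theta_*(V,x)=\infty$.
Otherwise $\theta(r)\to0$, so the last term above is absorbed by the left-hand side for small $r$, and we conclude as before.
Finally, the main theorem of \cite{DDG} states that, under the atomic condition, a varifold is rectifiable if $\delta_FV$ is a Radon measure and $\Theta_*(V,\cdot)>0$ almost everywhere.
\end{proof}

\subsection{Convex geometry}
Barthe's reverse Brascamp--Lieb inequality \cite{Barthe} bounds the volume of a Minkowski sum $\sum_jp_jL_j^*E_j$ from below.
For convex sets, Theorem \ref{main} gives a Lipschitz version.

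\begin{corollary}\label{barthe}
Let $\cK$ and $\mathbf p$ be as in Theorem \ref{main}.
Let $\Psi:\R^{n_1}\times\dots\times\R^{n_m}\to\R^n$ be a Lipschitz map whose partial differentials satisfy $(d_1\Psi^*,\dots,d_m\Psi^*)\in\cK$ almost everywhere.
Then
\[
|\Psi(E_1\times\dots\times E_m)|\geq c\prod_{j=1}^m|E_j|^{p_j}
\]
for all convex bodies $E_j\subset\R^{n_j}$, where $c>0$ depends only on $\cK$ and $\mathbf p$.
\end{corollary}

\begin{proof}
By John's theorem we may suppose that $E_j$ is a rectangular box, with sides of length $l_{j,i}$ in orthonormal directions $e_{j,i}$.
Let $X$ be uniformly distributed on $\prod_jE_j$, let $\mu$ be the law of $\Psi(X)$, and put $L_j(y)=\E[d_j\Psi(X)^*\mid\Psi(X)=y]$.
By convexity, $\mathbf L$ may be taken to have values in $\cK$.
For a test function $\varphi$,
\[
\Bigl|\int e_{j,i}\cdot L_j\nabla\varphi\,d\mu\Bigr|=\bigl|\E\,\partial_{e_{j,i}}(\varphi\circ\Psi)(X)\bigr|\leq\frac{2\|\varphi\|_\infty}{l_{j,i}},
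\]
and so $\cD(L_j,\mu)\leq2^{n_j}/|E_j|$.
By H\"older's inequality, the density $f$ of $\mu$ satisfies $\int f^{1+\epsilon}\geq|\Psi(\prod_jE_j)|^{-\epsilon}$.
Now apply \eqref{nlbl}.
\end{proof}

\section{The proof strategy}\label{Sect:strategy}
As in \cite{BBBCF}, we localise with gaussians and keep the passage between scales tight.
The difference is that the field $A$ need not become nearly constant on small balls at any prescribed rate.
What it has instead is a martingale structure.
If we zoom in on a point chosen according to $\mu$, then the averages of $A$ over the successive windows form a bounded martingale, so the sum of the \emph{squares} of their increments has bounded expectation.
To use this, we need every error to be quadratic in the increments.

Suppose for a moment that $d=n$ and $\sigma=0$.
Let $u$ and $ua$ be the heat extensions of $\mu$ and $A\mu$, so that $a$ is a local average of $A$.
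Then
\[
a\nabla\log u=-\Div a.
\]
The rate at which $\mu$ concentrates as we zoom in is $|\nabla\log u|^2$, and the quadratic variation of the martingale accumulates at the rate $|\nabla a|^2$.
As $a$ is invertible, the second controls the first.

When $d<n$, the equation gives no control of $\nabla\log u$ in $n-d$ directions, and these directions move with $a$.
Attempting to follow them produces errors that are linear in the increments.
We avoid this by not localising in those directions at all.
We choose $d$ coordinates on which the current average of $A$ is injective, and zoom in on these alone.
When the average has moved by a fixed amount we stop, choose new coordinates and start again.
Each restart costs a constant, and a bounded martingale can make only boundedly many such moves on average.

Several ingredients here are standard.
Projecting a varifold onto a $d$-plane goes back to Allard and Almgren; see \cite{All86,DP}.
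The random gaussian windows are those of Eldan's stochastic localisation \cite{Eldan}, and the entropy identity in Lemma \ref{entropy} is F\"ollmer's; see \cite{Lehec}.
Controlling a density by the square function of its logarithm is familiar from the theory of $A_\infty$ weights \cite{FKP}.
Heat extensions have been used to prove endpoint estimates under differential constraints by Stolyarov \cite{Sto}.

\section{The induction on scales}\label{S4}\label{Sect:ind}

\subsection{Setting up the induction}
Let $\cA$ be as in Theorem \ref{mono}, and write $|b|$ for the Hilbert--Schmidt norm of a matrix $b$.
Choose $0<\kappa\leq1\leq R$ so that every $b\in\cA$ has $|b|\leq R$ and has $d$th singular value at least $2\kappa$.
Until the end of Section \ref{Sect:monoproof}, constants depend only on $n$, $\kappa$ and $R$.

We call a pair $(\mu,A)$ \emph{admissible} if it satisfies the hypotheses of Theorem \ref{mono}, and we then write $\sigma=\Div(A\mu)$ and
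\[
\bar A(\mu)=\frac1{\|\mu\|}\int A\,d\mu\in\cA.
\]
Since $\mu$ and $\sigma$ are finite, the identity
\begin{equation}\label{weak}
\int A\nabla\varphi\,d\mu=-\int\varphi\,d\sigma
\end{equation}
extends by truncation to all smooth $\varphi$ that are bounded and have bounded gradient.
If such a $\varphi$ is nonnegative and $\varphi\mu\neq0$, then $(\varphi\mu,A)$ is admissible, with divergence $\varphi\sigma+(A\nabla\varphi)\mu$.
If $\sigma$ were zero, then taking $\varphi(x)=\lambda\sin(x_i/\lambda)$ in \eqref{weak} and letting $\lambda\to\infty$ would give $\bar A(\mu)=0$, which is not in $\cA$.
So $\sigma\neq0$, and we may define
\[
D(\mu)=\frac{\|\sigma\|^d}{\|\mu\|^{d-1}},\qquad M_\rho\mu(x)=\sup_{r\geq\rho}\frac{\mu(B(x,r))}{r^d},\qquad M\mu=\sup_{\rho>0}M_\rho\mu.
\]
The goal of this section is the following logarithmic estimate.

\begin{proposition}\label{logprop}
Every admissible pair satisfies
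\[
\int\log^+\frac{M\mu}{D(\mu)}\,d\mu\leq C\|\mu\|.
\]
\end{proposition}

Fix $K>0$ and put $\ell_K=\min(\log^+,K)$, so that $\ell_K(st)\leq\log^+s+\ell_K(t)$.
We induct on the quantity
\[
\cC(\mu,\rho)=\frac1{\|\mu\|}\int\ell_K\Bigl(\frac{M_\rho\mu}{D(\mu)}\Bigr)\,d\mu\in[0,K].
\]
It is unchanged if $\mu$ is multiplied by a constant, or if $(\mu,A)$ and $\rho$ are dilated together, and so is $\bar A(\mu)$.
To count the restarts, we use the function
\[
\Phi(b)=R^2+1-|b|^2,
\]
which takes values in $[1,R^2+1]$ on $\cA$.

\begin{proposition}[Recursive inequality]\label{recursive}
There is a constant $C_0$, independent of $K$, with the following property.
For each admissible $(\mu,A)$ and $\rho>0$, there are a random admissible pair $(\mu',A)$ and an event $\Omega$ such that
\begin{align}
\cC(\mu,\rho)&\leq C_0+\E[\one_\Omega\,\cC(\mu',\rho)],\label{rec1}\\
\E[\one_\Omega\,\Phi(\bar A(\mu'))]&\leq\Phi(\bar A(\mu))-\kappa^2/2.\label{rec2}
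\end{align}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{logprop}]
Let $S$ be the supremum of $\cC(\mu,\rho)/\Phi(\bar A(\mu))$ over all admissible pairs and all $\rho>0$.
Then $S\leq K<\infty$.
By \eqref{rec1} and \eqref{rec2},
\[
\frac{\cC(\mu,\rho)}{\Phi(\bar A(\mu))}\leq S-\frac{S\kappa^2/2-C_0}{\Phi(\bar A(\mu))}.
\]
If $S\kappa^2/2>C_0$, then the right-hand side is at most $S-(S\kappa^2/2-C_0)/(R^2+1)$, contrary to the definition of $S$.
Hence $\cC(\mu,\rho)\leq2C_0(R^2+1)/\kappa^2$.
Now let $K\to\infty$ and $\rho\to0$, using monotone convergence.
\end{proof}

In proving Proposition \ref{recursive} we may normalise so that
\[
\|\mu\|=1\qquad\text{and}\qquad\|\sigma\|=1/2,
\]
and thus $D(\mu)=2^{-d}$.
If $\rho\geq1$, then $M_\rho\mu\leq1$, and we may take $\mu'=\mu$ and $\Omega=\emptyset$.
We therefore assume that $\rho<1$.

\subsection{Gaussian preliminaries}
Let $b=\bar A(\mu)$.
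By the singular value decomposition, there is a linear map $P:\R^n\to\R^d$ with $PP^*=I$ and $|bP^*\xi|\geq2\kappa|\xi|$ for all $\xi\in\R^d$.
Let $g_t(y)=(2\pi t)^{-d/2}e^{-|y|^2/2t}$.
Define functions $u$, $a$ and $h$ of $(y,t)\in\R^d\times(0,\infty)$ by
\[
u=\int g_t(y-Px)\,d\mu(x),\quad ua=\int g_t(y-Px)A(x)\,d\mu(x),\quad uh=\int g_t(y-Px)\,d|\sigma|(x).
\]
These functions are smooth, $u$ is positive, and $a$ takes values in $\cA$.
Their gradients are taken in $y$.

\begin{lemma}\label{gradient}
If $|a(y,t)-b|\leq\kappa$, then $\kappa|\nabla\log u|\leq\sqrt d\,|\nabla a|+h$ at $(y,t)$.
\end{lemma}

\begin{proof}
Let $(e_i)$ be the standard basis of $\R^d$.
Taking $\varphi(x)=g_t(y-Px)$ in \eqref{weak} gives
\[
\sum_{i=1}^d\partial_i(ua)P^*e_i=\int g_t(y-Px)\,d\sigma(x).
\]
On expanding the derivative and dividing by $u$, we obtain $|aP^*\nabla\log u|\leq\sum_i|\partial_ia|+h$.
Finally, $|aP^*\xi|\geq\kappa|\xi|$ when $|a-b|\leq\kappa$.
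\end{proof}

We now define the random windows.
Under a probability measure $\QQ$, let $(Y_s)_{0\leq s\leq1}$ be a Brownian motion in $\R^d$ such that $Y_0$ has density $u(\cdot,1)$, and let $(\cF_s)$ be its filtration.
For a function $w$ of $(y,t)$, we write $w_s=w(Y_s,1-s)$.
Put $s_*=1-\rho^2$.
For each $x$, the process $g_{1-s}(Y_s-Px)$ is a bounded $\QQ$-martingale on $[0,s_*]$.
Define the joint law $\PP$ of a point $X\in\R^n$ and the path $Y$ by
\[
d\PP=u_0^{-1}\,g_{\rho^2}(Y_{s_*}-Px)\,d\mu(x)\,d\QQ.
\]
We write $\E$ and $\E_\QQ$ for the two expectations.
By optional stopping, $X$ has law $\mu$, and for each stopping time $\tau\leq s_*$ the following hold:
\begin{itemize}
\item on $\cF_\tau$, the density of $\PP$ with respect to $\QQ$ is $u_\tau/u_0$;
\item given $\cF_\tau$, the law of $X$ is $u_\tau^{-1}g_{1-\tau}(Y_\tau-Px)\,d\mu(x)$;
\item $a_\tau=\E[A(X)\mid\cF_\tau]$, and $\E h_\tau=\E_\QQ[(uh)_0/u_0]=\|\sigma\|=1/2$.
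\end{itemize}
In particular, $(a_s)$ is a bounded $\PP$-martingale with mean $b$.
From now on,
\[
\tau=s_*\wedge\inf\{s\geq0:|a_s-b|\geq\kappa\ \text{or}\ h_s\geq1\}.
\]
Note that $\tau$ may be $0$.

\begin{lemma}\label{entropy}
The random variable $\log(u_\tau/u_0)$ is $\PP$-integrable, and $\E\log(u_\tau/u_0)\leq C$.
\end{lemma}

\begin{proof}
By Girsanov's theorem, $\beta_s=Y_s-Y_0-\int_0^s(\nabla\log u)_{s'}\,ds'$ is a $\PP$-Brownian motion on $[0,s_*]$.
Since $u$ and $ua$ solve the heat equation, It\^o's formula gives
\[
da_s=(\nabla a)_s\cdot d\beta_s,\qquad d\log u_s=(\nabla\log u)_s\cdot d\beta_s+\tfrac12|\nabla\log u|_s^2\,ds.
\]
The first identity shows that $\E\int_0^\tau|\nabla a|_s^2\,ds=\E|a_\tau|^2-\E|a_0|^2\leq R^2$.
For $s<\tau$, Lemma \ref{gradient} applies and $h_s<1$.
Hence
\[
\tfrac12\,\E\int_0^\tau|\nabla\log u|_s^2\,ds\leq\kappa^{-2}(dR^2+1),
\]
and the second identity completes the proof.
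\end{proof}

At the time $\tau$, the window has width $\sqrt{1-\tau}$.
We need to know that it is not too heavy, and that $X$ does not lie far out in its tail.
The latter is not automatic, because $\tau$ is random.
Define
\[
v(y,t)=\sup_{t\leq t'\leq1}u(y,2t')\qquad\text{and}\qquad Z=\frac{Y_\tau-PX}{\sqrt{1-\tau}}.
\]

\begin{lemma}\label{maximal}
We have $\E\log^+v_\tau\leq C$ and $\E|Z|^2\leq C$.
\end{lemma}

\begin{proof}
Put $w=u(Y_0,16)$, so that $w\leq1$.
We first show that
\begin{equation}\label{half}
\E_\QQ[v_\tau^{1/2}\mid Y_0]\leq Cw^{1/2}.
\end{equation}
Let $u^*(y)=\sup_{0<t\leq4}u(y,t)$.
If $|y-y'|\leq\sqrt t$ and $t'\geq t$, then $g_{2t'}(y-z)\leq Cg_{4t'}(y'-z)$ for all $z$, and so $v(y,t)\leq Cu^*(y')$.
Under $\QQ$, given $\cF_\tau$, the event $|Y_1-Y_\tau|\leq\sqrt{1-\tau}$ has a fixed positive probability.
The left-hand side of \eqref{half} is therefore at most $C\,\E_\QQ[u^*(Y_1)^{1/2}\mid Y_0]$.

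To estimate this, we translate so that $Y_0=0$.
For $t\leq4$,
\[
g_t(y-z)\leq Cg_{2t}(y-z)\,e^{-|y-z|^2/16}\leq Ce^{|y|^2/16}\,g_{2t}(y-z)\,e^{-|z|^2/32}.
\]
Thus $u^*(y)\leq Ce^{|y|^2/16}\mathcal M\nu(y)$, where $\mathcal M$ is the Hardy--Littlewood maximal operator on $\R^d$ and $\nu$ is the push-forward of $e^{-|Px|^2/32}\mu$ under $P$.
Note that $\|\nu\|\leq Cw$.
By the weak type $(1,1)$ inequality for $\mathcal M$,
\[
\int(u^*)^{1/2}g_1\leq C\int(\mathcal M\nu)^{1/2}e^{-|y|^2/4}\,dy\leq C\int_0^\infty\min(1,\|\nu\|\lambda^{-2})\,d\lambda\leq Cw^{1/2}.
\]
This proves \eqref{half}.

Next, let $G=1+(v_\tau/w)^{1/2}$.
By Jensen's inequality and \eqref{half},
\[
\E\log(Gu_0/u_\tau)\leq\log\E[Gu_0/u_\tau]=\log\E_\QQ G\leq C.
\]
With Lemma \ref{entropy}, this gives
\begin{equation}\label{vw}
\E\log^+(v_\tau/w)\leq C,
\end{equation}
and the first assertion follows because $w\leq1$.

For the second, the formula for the conditional law of $X$ gives
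\[
\E[e^{|Z|^2/4}\mid\cF_\tau]=2^{d/2}\,\frac{u(Y_\tau,2(1-\tau))}{u_\tau}\leq2^{d/2}\,\frac{v_\tau}{w}\cdot\frac{w}{u_\tau}.
\]
Moreover, $\E[w/u_\tau]=\E_\QQ[w/u_0]=\int u(y,16)\,dy=1$.
Taking logarithms, and using Jensen's inequality and \eqref{vw}, we conclude that $\E|Z|^2\leq C$.
\end{proof}

\subsection{Proof of the recursive inequality}
Write $t=1-\tau$, and define
\[
\Omega=\{\tau<s_*\},\qquad\varphi(x)=e^{-|Y_\tau-Px|^2/2t},\qquad\mu'=\varphi\mu.
\]
Then $(\mu',A)$ is admissible.
The conditional law of $X$ given $\cF_\tau$ is $\mu'/\|\mu'\|$, and so $\bar A(\mu')=a_\tau$.

\begin{proof}[Proof of \eqref{rec2}]
Since $\E a_\tau=b$, we have $\E\,\Phi(a_\tau)=\Phi(b)-\E|a_\tau-b|^2$.
As $\Phi\geq1$, it follows that
\[
\E[\one_\Omega\Phi(a_\tau)]\leq\Phi(b)-\E\bigl[|a_\tau-b|^2+\one_{\Omega^c}\bigr].
\]
If $h_\tau<1$, then either $|a_\tau-b|\geq\kappa$ or $\Omega$ fails, so the last bracket is at least $\kappa^2$.
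Since $\E h_\tau=1/2$, this happens with probability at least $1/2$.
\end{proof}

\begin{proof}[Proof of \eqref{rec1}]
We first estimate $D(\mu')$.
We have $\|\mu'\|=(2\pi t)^{d/2}u_\tau\leq Ct^{d/2}v_\tau$.
The divergence of $A\mu'$ is $\sigma'=\varphi\sigma+(A\nabla\varphi)\mu$, and hence
\[
\frac{\|\sigma'\|}{\|\mu'\|}\leq h_\tau+Rt^{-1/2}\,\E[\,|Z|\mid\cF_\tau].
\]
As $t\leq1$, we obtain $D(\mu')\leq Cv_\tau\bigl(h_\tau+\E[\,|Z|\mid\cF_\tau]\bigr)^d$.
By Lemma \ref{maximal},
\begin{equation}\label{newD}
\E\log^+D(\mu')\leq C.
\end{equation}

Next we estimate $r^{-d}\mu(B(X,r))$ for $r\geq\rho$.
It is at most $1$ when $r\geq1$.
If $\sqrt t\leq r\leq1$, then $|Y_\tau-Px|\leq(1+|Z|)r$ for all $x\in B(X,r)$, and so
\[
r^{-d}\mu(B(X,r))\leq Ce^{(1+|Z|)^2/4}\,u(Y_\tau,2r^2)\leq Ce^{(1+|Z|)^2/4}\,v_\tau.
\]
The remaining range $\rho\leq r<\sqrt t$ is empty unless $\Omega$ holds.
In this range, $\varphi\geq e^{-(1+|Z|)^2/2}$ on $B(X,r)$, and so
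\[
r^{-d}\mu(B(X,r))\leq e^{(1+|Z|)^2/2}\,D(\mu')\,\frac{M_\rho\mu'(X)}{D(\mu')}.
\]
Since $D(\mu)=2^{-d}$, the three cases together give
\[
\ell_K\Bigl(\frac{M_\rho\mu(X)}{D(\mu)}\Bigr)\leq C+(1+|Z|)^2+\log^+v_\tau+\log^+D(\mu')+\one_\Omega\,\ell_K\Bigl(\frac{M_\rho\mu'(X)}{D(\mu')}\Bigr).
\]
The left-hand side has expectation $\cC(\mu,\rho)$.
The conditional expectation of the last term, given $\cF_\tau$, is $\one_\Omega\,\cC(\mu',\rho)$.
The other terms have bounded expectation, by Lemma \ref{maximal} and \eqref{newD}.
\end{proof}

\section{Almost monotonicity and the nonlinear Brascamp--Lieb inequality}\label{Sect:main}

\subsection{Self-improvement}
A good-$\lambda$ argument turns the logarithm in Proposition \ref{logprop} into a power.

\begin{proposition}\label{power}
There is a constant $\epsilon_0>0$ such that every admissible pair satisfies
\[
\int\Bigl(\frac{M\mu}{D(\mu)}\Bigr)^{\epsilon_0}d\mu\leq C\|\mu\|.
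\]
\end{proposition}

\begin{proof}
Normalise so that $\|\mu\|=\|\sigma\|=1$, and put $E_\lambda=\{M\mu>\lambda\}$.
Fix $\lambda\geq1$.
Let $N$ be the set of $x$ such that $|\sigma|(B(x,r))>\lambda^{1/d}\mu(B(x,r))$ for some $r\leq7$.
By the Besicovitch covering theorem, $\mu(N)\leq C\lambda^{-1/d}$; see \cite[Chapter 2]{Mattila}.

For $x\in E_\lambda\setminus N$, the set of radii $r$ with $\mu(B(x,r))>\lambda r^d$ is nonempty and bounded by $\lambda^{-1/d}$.
Choose $r_x$ in this set, larger than half of its supremum.
Then
\begin{equation}\label{doubling}
\mu(B(x,r_x))>\lambda r_x^d,\qquad\text{while}\qquad\mu(B(x,r))\leq\lambda r^d\quad\text{for all }r\geq2r_x.
\end{equation}
By the Vitali covering lemma, there are disjoint balls $B_i=B(x_i,r_i)$ of this kind such that the dilates $5B_i$ cover $E_\lambda\setminus N$.
The first inequality in \eqref{doubling} shows that $B_i\subseteq E_{2^{-d}\lambda}$.

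Let $\chi_i$ be a smooth cutoff that equals $1$ on $6B_i$, is supported in $7B_i$ and satisfies $|\nabla\chi_i|\leq2/r_i$, and let $\mu_i=\chi_i\mu$.
By \eqref{doubling}, $\|\mu_i\|$, $\mu(B_i)$ and $\mu(7B_i)$ are all comparable to $\lambda r_i^d$.
Since $x_i\notin N$ and $\lambda^{1/d}\leq1/r_i$, we have $\|\Div(A\mu_i)\|\leq3R\,\mu(7B_i)/r_i$.
Hence $D(\mu_i)\leq C\lambda$.

If $y\in5B_i$ and $r\geq r_i$, then $\mu(B(y,r))\leq\mu(B(x_i,6r))\leq6^d\lambda r^d$.
So if $K>6^d$, then $M\mu_i>K\lambda$ on $5B_i\cap E_{K\lambda}$.
For large $K$, Proposition \ref{logprop} and Chebyshev's inequality now give
\[
\mu(5B_i\cap E_{K\lambda})\leq\frac{C}{\log K}\,\mu(B_i).
\]
Fixing $K$ large enough and summing over $i$, we obtain
\[
\mu(E_{K\lambda})\leq\tfrac12\mu(E_{2^{-d}\lambda})+C\lambda^{-1/d}\qquad(\lambda\geq1).
\]
By iteration, $\mu(E_\lambda)\leq C(k+1)2^{-k}$ when $\lambda=(2^dK)^k$, and the proposition follows.
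\end{proof}

\subsection{Proof of Theorem \ref{mono}}\label{Sect:monoproof}
We have already seen that $\sigma\neq0$.
Normalise so that $\|\mu\|=1$ and $r_0=1$, and hence $\|\sigma\|\leq1$.
Let $X$ have law $\mu$, let $Z$ now be an independent standard gaussian vector in $\R^n$, and let $Y=X+Z$.
Put $\mu_y=e^{-|y-\cdot|^2/2}\mu$ and $\sigma_y=\Div(A\mu_y)$.
Then $Y$ has density $(2\pi)^{-n/2}\|\mu_y\|$, and the conditional law of $X$ given $Y$ is $\mu_Y/\|\mu_Y\|$.

For $r\leq1$, we have $\mu(B(X,r))\leq e^{(1+|Z|)^2/2}\mu_Y(B(X,r))$.
Therefore
\begin{equation}\label{four}
\sup_{r\leq1}\frac{r^{-d}\mu(B(X,r))}{\mu(B(X,1))}\leq e^{(1+|Z|)^2/2}\cdot\frac{M\mu_Y(X)}{D(\mu_Y)}\cdot\Bigl(\frac{\|\sigma_Y\|}{\|\mu_Y\|}\Bigr)^d\cdot\frac{\|\mu_Y\|}{\mu(B(X,1))}.
\end{equation}
By H\"older's inequality, it suffices to show that each of the four factors has a bounded moment of some fixed positive order.
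This is clear for the first factor.
For the second, it is Proposition \ref{power}, applied conditionally on $Y$.
For the third,
\[
\E\frac{\|\sigma_Y\|}{\|\mu_Y\|}=(2\pi)^{-n/2}\int\|\sigma_y\|\,dy\leq1+R\sqrt n.
\]
For the fourth, partition $\R^n$ into congruent cubes $Q$ of diameter $1$.
Then $\int_Q\mu(B(x,1))^{-1}\,d\mu(x)\leq1$ for each $Q$, and so
\[
\E\frac{\|\mu_Y\|}{\mu(B(X,1))}=2^{-n/2}\iint\frac{e^{-|x-x'|^2/4}}{\mu(B(x,1))}\,d\mu(x)\,d\mu(x')\leq\int\sum_Q\sup_{x\in Q}e^{-|x-x'|^2/4}\,d\mu(x')\leq C.
\]
This proves \eqref{monoineq}.\qed

\subsection{Proof of Theorem \ref{main}}
Different rows of the $L_j$ may control $\mu$ at very different scales.
We arrange them accordingly, and apply Theorem \ref{mono} once in each range of scales.

For each $j$, choose an orthonormal basis of $\R^{n_j}$ that attains the minimum in $\cD(L_j,\mu)$.
List the rows of all the $L_j$ in these bases as $v_1,\dots,v_k$, where $k=\sum_jn_j$, in such a way that the numbers $\gamma_i=\|\Div(v_i\mu)\|$ are nondecreasing.
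Let $q_i=p_j$ if $v_i$ is a row of $L_j$, and let $Q_i=q_1+\dots+q_i$.
Then $Q_k=n$ and
\[
\prod_{j=1}^m\cD(L_j,\mu)^{p_j}=\prod_{i=1}^k\gamma_i^{q_i}.
\]

Let $A_i$ be the matrix with rows $v_1,\dots,v_i$, regarded as a linear function of $\mathbf L\in\cK$.
We claim that its rank is at least $Q_i$.
Let $W=\ker A_i$, and suppose that $k_j$ of these rows come from $L_j$.
Then $\dim(L_jW)\leq n_j-k_j$, and so \eqref{char} gives
\[
n-\operatorname{rank}A_i=\dim W\leq\sum_{j=1}^mp_j(n_j-k_j)=n-Q_i,
\]
as claimed.
Thus $A_i$ ranges over a compact convex set of matrices of rank at least $d_i=\lceil Q_i\rceil\geq1$.
By the compactness of $\cK$ and of the orthogonal groups, the $d_i$th singular value is bounded below, uniformly in the choice of bases and ordering.
So Theorem \ref{mono} applies to $(\mu,A_i)$ with uniform constants.

In particular, $\gamma_1>0$.
Put $r_i=1/(k\gamma_i)$, so that $r_1\geq\dots\geq r_k$ and $\|\Div(A_i\mu)\|\leq1/r_i$.
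Theorem \ref{mono} provides $\epsilon_1>0$ and functions $G_i$, with $\int G_i^{\epsilon_1}\,d\mu\leq C$, such that
\[
\mu(B(x,r))\leq G_i(x)\,(r/r_i)^{Q_i}\,\mu(B(x,r_i))\qquad(0<r\leq r_i)
\]
for $\mu$-almost every $x$.
Here we have used that $d_i\geq Q_i$.
Chaining these inequalities, and using $\mu(B(x,r_1))\leq1$, we find that for $r\leq r_k$,
\[
\mu(B(x,r))\leq\prod_{i=1}^kG_i(x)\cdot\Bigl(\frac r{r_k}\Bigr)^n\prod_{i=1}^{k-1}\Bigl(\frac{r_{i+1}}{r_i}\Bigr)^{Q_i}=k^nr^n\prod_{i=1}^kG_i(x)\,\gamma_i^{q_i}.
\]
The upper $n$-dimensional density of $\mu$ is therefore finite $\mu$-almost everywhere, and so $\mu$ is absolutely continuous \cite[Chapter 2]{Mattila}.
Its density satisfies $f\leq C\prod_iG_i\gamma_i^{q_i}$ at $\mu$-almost every point.
With $\epsilon=\epsilon_1/k$, H\"older's inequality gives
\[
\int f^{1+\epsilon}=\int f^\epsilon\,d\mu\leq C\prod_{i=1}^k\gamma_i^{\epsilon q_i},
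\]
which is \eqref{nlbl}.\qed

\end{document}
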